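\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\Haus}[1]{{\mathcal H}^{#1}}
\newcommand{\Leb}[1]{{\mathcal L}^{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title[Calder\'on--Zygmund estimates for prescribed mean curvature]{Calder\'on--Zygmund estimates for the prescribed mean curvature measure equation}
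\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean curvature of a graph over a ball of $\R^n$ controls its whole second fundamental form in $L^p$ of a smaller ball, with no assumption on the height or on the slope of the graph. The estimate holds for every $1<p<\infty$ when $n\le 7$, and exactly for $1<p<8$ when $n\ge8$. We apply it to $BV$ solutions of the prescribed mean curvature equation with a signed measure as datum. Their second fundamental form exists almost everywhere and lies in weak $L^1$, its trace is the density of the measure, and their unit normal has half a derivative. Examples show that the exponents $8$ and $1/2$ are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\ge2$, a bounded open set $\Omega\subset\R^n$ and a finite signed Radon measure $\mu$ on $\Omega$. This paper is about the regularity of the weak solutions $u\in BV(\Omega)$ of
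\begin{equation}\tag{PMCM}\label{eq:PMCM}
\dv\left(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\right)=\mu\quad\text{on }\Omega .
\end{equation}
For $\Delta u=\mu$ the answer is given by the Calder\'on--Zygmund theory: the pointwise Hessian is locally in weak $L^1$, and it is in $L^p$ if $\mu$ is, for $1<p<\infty$. We establish the corresponding theory for \eqref{eq:PMCM}.

\subsection{Context and earlier results}
For Lipschitz data, the solvability of \eqref{eq:PMCM} was characterized by Giusti \cite{Gi78}. Nonnegative measures were treated by Ziemer \cite{Zi} and by Dai, Trudinger and Wang \cite{DTW}. Leonardi and Comi \cite{LC} gave a weak formulation for signed measures, which may charge hypersurfaces, and constructed solutions. The parametric problem was studied by Schmidt \cite{Sch}, and Ficola and Schmidt \cite{FS} removed the structural assumptions of \cite{LC} from the existence theory for minimizers. The optimal regularity of weak solutions is one of the problems left open in \cite{LC}.

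The obstacle is the lack of a gradient bound. The estimate of Bombieri, De Giorgi and Miranda \cite{BDM} extends to Lipschitz data, but not to H\"older data. For instance, let $0<\alpha<1$ and define $u$ on $(-1,1)$ by $u'/\sqrt{1+u'^2}=1-|x|^{1+\alpha}$. Then the datum is $C^{0,\alpha}$ and $u'$ is unbounded, and $u$ remains a weak solution if we add an upward jump at the origin. So the ellipticity ratio is really unbounded. The nonlinear Calder\'on--Zygmund theory for operators of $p$-Laplace type \cite{CP,Mi,AKM,CM} does not apply.

The geometric theory gives $C^{1,\alpha}$ and $W^{2,p}$ regularity near flat points when the mean curvature has supercritical summability \cite{Al,Mas,Du}. It also gives second order rectifiability when the first variation is a measure \cite{Me}. For \eqref{eq:PMCM}, the latter hypothesis would ask the slope to be summable with respect to $|\mu|$.

Curvature estimates which do not depend on the slope are classical for \emph{minimal} graphs. The pointwise estimate of Heinz \cite{He} holds for $n\le7$ by a theorem of Simon \cite{Si76}, and fails for $n\ge 8$ by \cite{BDG}. In all dimensions, the curvature of an area minimizing hypersurface is locally in weak $L^7$ with respect to its area \cite{CN,NV}. Estimates for variable mean curvature, such as \cite{EH}, involve derivatives of the datum.

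\subsection{Description of the results}
Let $a(\xi)$ be the Hessian matrix of $\xi\mapsto\sqrt{1+|\xi|^2}$. For a smooth function $u$ we set
\[
T_u=\frac{\nabla u}{\sqrt{1+|\nabla u|^2}},\qquad N_u=\frac{(-\nabla u,1)}{\sqrt{1+|\nabla u|^2}},\qquad A_u=a(\nabla u)^{1/2}\,D^2u\;a(\nabla u)^{1/2}.
\]
Thus $N_u$ is the unit normal to the graph, the eigenvalues of $A_u$ are the principal curvatures, and $H_u:=\dv T_u=\tr A_u$ is the mean curvature. We regard all of these as functions on the base and integrate them with respect to the Lebesgue measure, as \eqref{eq:PMCM} suggests. Let
\[
p_n=\infty\quad\text{if }n\le7,\qquad\qquad p_n=8\quad\text{if }n\ge8 .
\]

\begin{theorem}[Calder\'on--Zygmund inequality]\label{thm:CZ}
Let $1<p<\infty$. There exists $C=C(n,p)$ such that
\begin{equation}\label{eq:CZ}
\int_{B_R}|A_u|^p\,dx\le C\left(R^{n-p}+\int_{B_{2R}}|H_u|^p\,dx\right)
\end{equation}
for all $R>0$ and all $u\in C^\infty(B_{2R})$, if and only if $p<p_n$.
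\end{theorem}

For $p=2$ the inequality follows from a classical integration by parts, see \eqref{eq:null}. We are not aware of earlier results for any other exponent. For $n\le7$ and $p>n$, it contains the Bernstein theorem.

The main result concerns the weak solutions of \cite{LC}. Their definition, and the meaning of $A_u$ for them, are given in Section \ref{sec:prelim}. We write $\mu=H\Leb n+\mu^s$, with $\mu^s$ singular.

\begin{theorem}[Regularity of weak solutions]\label{thm:main}
Let $u$ be a weak solution of \eqref{eq:PMCM}. Then $u$ has second derivatives in the Lusin sense, and $\tr A_u=H$ a.e.\ in $\Omega$. Moreover, for every ball $B_{2R}=B_{2R}(x_0)\subset\Omega$ there is a measurable function $g\ge0$ on $B_R$ such that, for all $x,x'\in B_R$ outside a null set,
\begin{equation}\label{eq:pointwise}
|A_u(x)|\le g(x),\qquad |N_u(x)-N_u(x')|^2\le |x-x'|\,\big(g(x)+g(x')\big),
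\end{equation}
and
\begin{equation}\label{eq:weak}
|\{g>t\}|\le \frac{C(n)}{t}\Big(R^{n-1}+|\mu|(B_{2R})\Big)\qquad\text{for all }t>0 .
\end{equation}
If $\mu^s=0$ and $1<p<p_n$, then also
\begin{equation}\label{eq:strong}
\int_{B_R}g^p\,dx\le C(n,p)\left(R^{n-p}+\int_{B_{2R}}|H|^p\,dx\right).
\end{equation}
\end{theorem}

No sign, smallness or non-extremality condition is imposed on $\mu$, and no norm of $u$ appears in the estimates.

\begin{corollary}\label{cor:main}
\emph{(i)} Every weak solution satisfies $N_u\in W^{s,2}_{\rm loc}(\Omega)$ for all $s<1/2$. If $\mu=H\Leb n$ with $H\in L^p_{\rm loc}(\Omega)$ and $1<p<p_n$, then $N_u\in W^{s,2p}_{\rm loc}(\Omega)$ for all $s<1/2$.

\emph{(ii)} Let $w\in C^\infty(B_{2R})$ have no critical points, and let $1<p<p_n$. Then \eqref{eq:CZ} holds with $H_u$ replaced by the $1$-Laplacian $\dv(\nabla w/|\nabla w|)$, and $A_u$ by the second fundamental form of the level sets of $w$.
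\end{corollary}

Section \ref{sec:examples} shows that these exponents cannot be improved. In particular, for $n\ge8$ there is a continuous weak solution with bounded datum and $A_u\notin L^8_{\rm loc}$. We do not know whether a weak type estimate holds at $p=8$. We also stress that our estimates do not see the vertical parts of the graph, which project onto a null set.

The proof starts from graphs with bounded mean curvature. Near a flat point, linear theory gives $A_u\in L^q$ for all finite $q$ with respect to the area. However, the Lebesgue measure on the base is the area times the weight $(1+|\nabla u|^2)^{-1/2}$. Over a fixed ball the area can be arbitrarily large, and the weight could concentrate where $A_u$ is large. To rule this out we consider the foliation of the cylinder by the vertical translates of the graph. In Section \ref{sec:flat} we show that the curvature of the leaves has bounded mean oscillation, with respect to volume, on boxes of width $\ell$ and thickness $\ell^2$ that follow the leaves. This is the key step, and it rests on a null Lagrangian adapted to the foliation. The Harnack inequality between two leaves is used as in \cite{So}.

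In Section \ref{sec:bounded} we estimate the set where the normal is not almost constant. We use the counting argument of Cheeger and Naber \cite{CN}, together with the idea, due to Chodosh, Mantoulidis and Schulze \cite{CMS}, of splitting cones which belong to different leaves. The exponent $8$ comes from here.

In Section \ref{sec:proofs} we show that a weak solution coincides, outside a set of measure $O(1/\Lambda)$, with a function whose mean curvature is bounded by $\Lambda$. This replaces the Calder\'on--Zygmund decomposition. The function is found by an $L^1$ penalization of the kind used in \cite{BGT,CE}, whose linear counterpart is partial balayage \cite{GS}, and it is estimated by the method of \cite{BS}. An iteration on level sets, in the spirit of Caffarelli and Peral \cite{CP}, completes the proofs. The Appendix contains the form of the John--Nirenberg lemma that we need.

\section{Preliminaries}\label{sec:prelim}

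The symbol $B_r(x)$ stands for an open ball of $\R^n$, and $\mathbf B_r(X)$ for one of $\R^{n+1}$. The projection $\R^{n+1}\to\R^n$ along $e_{n+1}$ is $\pi$. By $\osc_EN$ we mean the diameter of $N(E)$, and by $F_E$ the mean value of $F$ on $E$. The constants $C,c>0$ depend only on $n$ and on the exponents involved, unless we say otherwise. We fix $\delta=1/100$.

If $S$ is a smooth vector field and $\varphi\in C^\infty_c$, two integrations by parts give
\begin{equation}\label{eq:null}
\int\varphi\,\tr\big((DS)^2\big)=\int\varphi\,(\dv S)^2+2\int(S\cdot\nabla\varphi)\dv S+\int D^2\varphi(S,S).
\end{equation}
For $S=T_u$ we have $DS=a(\nabla u)D^2u$, and so $\tr((DS)^2)=|A_u|^2$.

\subsection{Weak solutions}
For $u\in BV(\Omega)$, let $\nabla u$ be the density of the absolutely continuous part of $Du$; this defines $T_u$ and $N_u$ a.e. Given a Borel function $\lambda:\Omega\to[0,1]$, let $u^\lambda=\lambda u^++(1-\lambda)u^-$, where $u^\pm$ are the approximate upper and lower limits.

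\begin{definition}[{\cite[Definition 1.1]{LC}}]\label{def:weak}
A function $u\in BV(\Omega)$ is a weak solution of \eqref{eq:PMCM} if, for some vector field $T$ with $|T|\le1$ and $\dv T=\mu$, and some $\lambda$ with $u^\lambda\in L^1_{\rm loc}(|\mu|)$,
\begin{equation}\label{eq:pairing}
\dv(uT)-u^\lambda\mu=\sqrt{1+|Du|^2}-\sqrt{1-|T|^2}\,\Leb n\quad\text{on }\Omega.
\end{equation}
\end{definition}

The absolutely continuous part of \eqref{eq:pairing} forces $T=T_u$ a.e., see the proof of \cite[Theorem 7.1]{LC}. Since $\mu=\dv T$, the measure $|\mu|$ vanishes on $\Haus{n-1}$-null sets, and it is at most $2\Haus{n-1}$ on rectifiable sets. Besides the identity $T=T_u$, we only need the following inequality of Kato type.

\begin{lemma}\label{lem:kato}
Let $u$ be a weak solution, $v\in C^\infty(\Omega)$ and $0\le\eta\in C^1_c(\Omega)$. Let $\psi\in C^1(\R)$ be nondecreasing, with $\psi$ and $\psi'$ bounded. Then
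\begin{equation}\label{eq:kato}
\int\eta\,\psi(v-u)H_v\,dx\le\int|\psi(v-u)|\big(\eta|H|+2|\nabla\eta|\big)\,dx+\|\psi\|_\infty\int\eta\,d|\mu^s| .
\end{equation}
\end{lemma}

\begin{proof}
For smooth $w$ let $\mathcal D(w)=\sqrt{1+|\nabla w|^2}-\sqrt{1-|T|^2}-T\cdot\nabla w$, which is nonnegative by the Cauchy--Schwarz inequality. By the convexity of the area integrand,
\[
(T_v-T)\cdot\nabla(v-w)\ge\mathcal D(v)-\mathcal D(w)\ge-\mathcal D(w).
\]
We test $\dv(T_v-T)=H_v\Leb n-\mu$ with $\eta\,\psi(v-w)$. This gives \eqref{eq:kato} with $w$ in place of $u$, and with the extra term $\|\psi'\|_\infty\int\eta\,\mathcal D(w)$ on the right. So it suffices to approximate $u$ in $L^1$ by smooth functions $w$ for which
\begin{equation}\label{eq:defect}
\int\eta\,\mathcal D(w)=\int\eta\Big(\sqrt{1+|\nabla w|^2}-\sqrt{1-|T|^2}\Big)dx+\int\eta w\,d\mu+\int w\,T\cdot\nabla\eta\,dx
\end{equation}
tends to $0$. Let $u_M$ be the truncation of $u$ at the levels $\pm M$. By \cite[Theorem 2.2]{LC} there are uniformly bounded smooth functions $w_k$ which converge to $u_M$ in $L^1(\Omega)$ and to $u_M^\lambda$ at $\Haus{n-1}$-a.e.\ point, and whose areas converge to that of $u_M$. Insert them in \eqref{eq:defect}, and let $k\to\infty$ and then $M\to\infty$. Dominated convergence applies because $|u_M^\lambda|\le|u^\lambda|+u^+-u^-\in L^1_{\rm loc}(|\mu|)$. The limit is $0$ by \eqref{eq:pairing}.
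\end{proof}

We say that $u$ has \emph{second derivatives in the Lusin sense} if almost all of $\Omega$ is covered by countably many measurable sets, on each of which $u$ agrees a.e.\ with a function that is $W^{2,1}_{\rm loc}$ in an open neighbourhood of the set. The derivatives of two such functions agree a.e.\ where the functions do. Hence they define $D^2u$ and $A_u$ almost everywhere, and the first derivatives obtained in this way coincide with $\nabla u$.

\subsection{Almost minimizers of the perimeter}
Let $v$ be smooth with $|H_v|\le\Lambda$, and let $U=\{(x,z):z<v(x)\}$ be its subgraph. The divergence theorem for the field $N_v\circ\pi$ shows that $U$ is a \emph{$\Lambda$-minimizer}, that is,
\[
P(U;\mathbf B)\le P(E;\mathbf B)+\Lambda|U\triangle E|\qquad\text{whenever }U\triangle E\Subset\mathbf B,
\]
for every ball $\mathbf B$ in the cylinder over the domain of $v$. A $0$-minimizer is called a minimizer. We always choose the open representative whose boundary is the support of the perimeter. We shall use the following facts.

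\begin{itemize}
\item[(M1)] The boundary of a $\Lambda$-minimizer is a $C^1$ hypersurface outside a closed set of Hausdorff dimension at most $n-7$. A sequence of $\Lambda_j$-minimizers with $\Lambda_j\to\Lambda$ has a subsequence converging in $L^1_{\rm loc}$ to a $\Lambda$-minimizer. Along it the perimeter measures converge, and the boundaries converge locally in the Hausdorff sense. Near each regular point of the limit, the boundaries converge in $C^1$. See \cite[Chapters 21, 26 and 28]{Mag}.
\item[(M2)] If $|H_v|\le1$ and $X\in\de U$, then $e^rr^{-n}P(U;\mathbf B_r(X))$ is nondecreasing in $r$, and it is at most $C$ for $r\le1$. A minimizer in $\R^{n+1}$ whose density ratio at $X$ is constant is a cone with vertex $X$. See \cite[\S17 and \S19]{Si83}.
\item[(M3)] A minimizer in $\R^{n+1}$ with nonempty boundary which contains a half-space, or is contained in one, is a half-space \cite[Theorem 17.4]{Gi84}.
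\item[(M4)] If $E\subset E'$ are minimizers whose boundaries are connected and intersect, then $E=E'$ \cite{Si87}.
\end{itemize}

\section{Graphs with almost constant normal}\label{sec:flat}

In this section the normal is close to a fixed direction, which may well be horizontal.

\begin{proposition}\label{prop:flat}
Let $v\in C^\infty(B_{10})$ satisfy $v(0)=0$, $|H_v|\le1$ and $\osc_{B_{10}}N_v\le\delta$. Then
\begin{gather}
|N_v(x)-N_v(x')|^2\le C|x-x'|\qquad\text{for }x,x'\in B_{1/2},\label{eq:half}\\
|B_{1/2}\cap\{|A_v|>t\}|\le Ce^{-ct}\,|B_3\cap\{|A_v|>1\}|\qquad\text{for }t\ge1.\label{eq:exp}
\end{gather}
Moreover, let $v_j$ be such functions, with $\|H_{v_j}\|_\infty\to0$ and $A_{v_j}\to0$ in measure. Then every local Hausdorff limit of their graphs contains a flat $n$-dimensional disc centred at the origin.
\end{proposition}

We choose orthonormal coordinates $(y,s)\in\R^n\times\R$ whose last axis has direction $N_v(0)$, and we set $Z_r=\{|y|<r,\ |s|<r\}$. The vertical translates of the graph foliate $Z_5$, and they have unit normal $N_v\circ\pi$. In the new coordinates their slope is a smooth field $V:Z_5\to\R^n$ with $|V|\le2\delta$. Therefore the leaf through a point $X=(y_X,s_X)\in Z_3$ is the graph of a smooth function
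\[
f_X:B_5\to(-4,4),\qquad\nabla f_X(y)=V(y,f_X(y)).
\]
We also call these functions leaves. Any two of them are ordered. We put
\[
M(X)=D^2f_X(y_X)=\big(D_yV+\de_sV\otimes V\big)(X).
\]
Curvatures do not depend on the coordinates, so
\begin{equation}\label{eq:MA}
a(V):M=H_v\circ\pi,\qquad|A_v\circ\pi|\le|M|\le2|A_v\circ\pi| .
\end{equation}
Each leaf solves a uniformly elliptic equation with bounded right-hand side. By \cite[Theorems 13.1 and 9.11]{GT}, $\|f\|_{W^{2,4n}(B_4)}\le C$ for every leaf $f$. Hence, for $y_0\in B_2$ and $r\le1$,
\begin{equation}\label{eq:basic}
[\nabla f]_{C^{0,3/4}(B_4)}\le C,\qquad\Big(\fint_{B_r(y_0)}|D^2f|^{2n}\Big)^{\frac1{2n}}\le Cr^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:leaves}
Assume that $|H_v|\le\Lambda\le1$. Let $f,\tilde f$ be leaves, and let $B=B_r(y_0)$ with $y_0\in B_2$ and $r\le1/2$. Then
\begin{gather}
\big|a(\nabla f(y_0)):(D^2f)_B\big|+\Big(\fint_B|D^2f-(D^2f)_B|^{2n}\Big)^{\frac1{2n}}\le C(\Lambda+\sqrt r),\label{eq:leafBMO}\\
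\sup_B\big(|f-\tilde f|+r|\nabla f-\nabla\tilde f|\big)\le C\Big(\inf_B|f-\tilde f|+\Lambda r^2\Big).\label{eq:harnack}
\end{gather}
\end{lemma}

\begin{proof}
Let $a_0=a(\nabla f(y_0))$ and
\[
h=a_0:D^2f=H_f+(a_0-a(\nabla f)):D^2f .
\]
By \eqref{eq:basic}, the $L^{2n}$ mean of $h$ on $B$ is at most $\Lambda+C\sqrt r$. This bounds the first term in \eqref{eq:leafBMO}. Call the second term $E(r)$. Write $f=f_1+f_2$ in $B$, where $f_1$ is the Newtonian potential of $h\chi_B$ for the operator $a_0:D^2$. The linear Calder\'on--Zygmund inequality for $f_1$ and the interior derivative estimates for $f_2$ give
\[
E(\theta r)\le C\theta E(r)+C\theta^{-1/2}(\Lambda+\sqrt r),\qquad0<\theta\le1/2 .
\]
We fix $\theta$ with $C\theta\le\theta^{3/4}$ and iterate, starting from $E(1/2)\le C$. This proves \eqref{eq:leafBMO}.

The function $d=|f-\tilde f|$ equals $f-\tilde f$ everywhere or $\tilde f-f$ everywhere. So $|\dv(b\nabla d)|\le2\Lambda$, where $b=\int_0^1a(t\nabla f+(1-t)\nabla\tilde f)\,dt$ is uniformly elliptic and uniformly H\"older continuous in $B_4$. Thus \eqref{eq:harnack} follows from the Harnack inequality and the $C^{1,\alpha}$ estimate \cite[Theorems 8.17, 8.18 and 8.32]{GT}.
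\end{proof}

We now pass from averages on one leaf to averages with respect to volume. For $X\in Z_2$ define
\[
Q_\Lambda(X,\ell)=\{(y,s):|y-y_X|<\ell,\ |s-f_X(y)|<\Lambda\ell^2\},\qquad\overline M(X,\ell)=(D^2f_X)_{B_{2\ell}(y_X)} .
\]
The volume of this box is $2|B_1|\Lambda\ell^{n+2}$.

\begin{lemma}\label{lem:key}
Assume that $|H_v|\le\Lambda\le1$. If $X\in Z_2$ and $0<\ell\le c\Lambda^2$, then
\[
\fint_{Q_\Lambda(X,\ell)}|M-\overline M(X,\ell)|^2\,dy\,ds\le C\Lambda^2 .
\]
\end{lemma}

\begin{proof}
Write $\overline M=\overline M(X,\ell)$, $B=B_{2\ell}(y_X)$ and $a_0=a(\nabla f_X(y_X))$. Let $\mathsf p$ be the quadratic polynomial with Hessian $\overline M$ that agrees with $f_X$ to first order at $y_X$. Since $\sqrt\ell\le\Lambda$, \eqref{eq:leafBMO} and Morrey's inequality give
\[
|f_X-\mathsf p|+\ell\,|\nabla f_X-\nabla\mathsf p|\le C_1\Lambda\ell^2\quad\text{in }B .
\]
We use the variable $\sigma=s-\mathsf p(y)$ in place of $s$; this change preserves volume. Let $\tau=(C_1+1)\Lambda\ell^2$ and $\mathcal R=B\times(-2\tau,2\tau)$. In the variables $(y,\sigma)$, the box is contained in $B_\ell(y_X)\times(-\tau,\tau)$. Set
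\[
G(y,\sigma)=V(y,\mathsf p(y)+\sigma)-\nabla\mathsf p(y).
\]
Applying \eqref{eq:harnack} to $f_X$ and to the leaf through a point of $\mathcal R$, we obtain
\begin{equation}\label{eq:G}
|G|\le C\Lambda\ell,\qquad|V-\nabla f_X(y_X)|\le C\ell^{3/4}\qquad\text{in }\mathcal R .
\end{equation}
By the chain rule, $E:=M-\overline M=D_yG+\de_\sigma G\otimes G$. Consider the vector field
\[
S=\big(a_0G,\ \tfrac12\,G\cdot a_0G\big):\mathcal R\to\R^{n+1}.
\]
Let $J$ be the $(n+1)\times n$ matrix obtained by adding the row $G$ below the identity matrix. Then $DS=J\,a_0\,DG$, while $DG\,J=E$. Since $E$ is symmetric, the cyclic property of the trace yields
\begin{equation}\label{eq:S}
\dv S=a_0:E,\qquad\tr\big((DS)^2\big)=\big|a_0^{1/2}Ea_0^{1/2}\big|^2\ge\tfrac12|E|^2 .
\end{equation}
Note that the transversal derivative $\de_\sigma G$, on which we have no bound, enters only through $E$. By \eqref{eq:MA},
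\[
a_0:E=H_v\circ\pi+(a_0-a(V)):(E+\overline M)-a_0:\overline M .
\]
We have $|\overline M|\le C\ell^{-1/4}$ by \eqref{eq:basic}. So \eqref{eq:leafBMO} and \eqref{eq:G} give $|\dv S|\le C\Lambda+C\ell^{3/4}|E|$.

Let $\zeta=\zeta_0((y-y_X)/\ell,\sigma/\tau)$, where $\zeta_0\in C_c^\infty(B_2\times(-2,2))$ is a fixed function equal to $1$ on $B_1\times(-1,1)$. By \eqref{eq:G}, the first $n$ components of $S$ are $O(\Lambda\ell)$ and the last one is $O(\Lambda\tau)$. Hence
\[
|S\cdot\nabla\zeta|\le C\Lambda,\qquad|D^2(\zeta^2)(S,S)|\le C\Lambda^2 .
\]
From \eqref{eq:null} with $\varphi=\zeta^2$ and from \eqref{eq:S} we conclude that
\[
\frac12\int\zeta^2|E|^2\le2\int\zeta^2(\dv S)^2+C\Lambda^2|\mathcal R|\le C\ell^{3/2}\int\zeta^2|E|^2+C\Lambda^2|\mathcal R| .
\]
If $c$ is small, the first term on the right is absorbed. Finally, $|\mathcal R|\le C|Q_\Lambda(X,\ell)|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
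Let $X,X'\in Z_1$ with $h=|X-X'|\le1/4$. The leaves $f_X$ and $f_{X'}$ differ by at most $2h$ at $y_X$. By \eqref{eq:harnack} with $r=\sqrt h$, their gradients differ there by at most $C\sqrt h$. Together with \eqref{eq:basic}, this gives $|V(X)-V(X')|\le C\sqrt h$. In the original coordinates
\[
B_{1/2}\times(-\tfrac12,\tfrac12)\subset Z_1,\qquad Z_2\subset B_3\times(-3,3),
\]
and \eqref{eq:half} follows. By Lemma \ref{lem:key} with $\Lambda=1$ and by \eqref{eq:basic}, the function $F=|M|$ satisfies the assumptions of Lemma \ref{lem:JN}. That lemma and \eqref{eq:MA} give \eqref{eq:exp} for $t\ge2$. For $1\le t\le2$ it is trivial.

For the last claim we pass to a subsequence along which the coordinate systems converge, and the leaves $f_j$ through the origin converge to some $f$ weakly in $W^{2,4n}(B_4)$. Fix $y\in B_1$, $\Lambda\in(0,1]$ and $\ell\le c\Lambda^2$. For large $j$, Lemma \ref{lem:key} applies to $v_j$ at the point $(y,f_j(y))$. It shows that $|M_j-\overline M_j|\le C\Lambda$ on half of a box whose volume does not depend on $j$. Since $M_j\to0$ in measure, we get $|(D^2f)_{B_{2\ell}(y)}|\le C\Lambda$. Letting $\ell\to0$ and then $\Lambda\to0$, we see that $f$ is affine in $B_1$.
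\end{proof}

\section{Graphs with bounded mean curvature}\label{sec:bounded}

Here we remove the assumption on the normal, and prove the following result.

\begin{theorem}\label{thm:bounded}
Let $0<q<p_n$, and let $v\in C^\infty(B_4)$ satisfy $|H_v|\le1$. Then
\[
|B_1\cap\{|A_v|>t\}|\le Ct^{-q}\,|B_4\cap\{|A_v|>1\}|\qquad\text{for all }t\ge1 .
\]
\end{theorem}

For such a function $v$ and for $x\in B_2$ we define
\[
\rho(x)=\max\{r\le1:\ \osc_{B_r(x)}N_v\le\delta\}.
\]
The function $\rho$ is positive and $1$-Lipschitz. We study it by compactness, using the fact that any two vertical translates of a subgraph are \emph{nested}, meaning that one contains the other.

\subsection{Limits of subgraphs}

\begin{lemma}\label{lem:halfspace}
Let $v_j\in C^\infty(B_{R_j})$, with $R_j\to\infty$ and $\|H_{v_j}\|_\infty\to0$. If the subgraphs $U_j$ converge to a half-space, then $\osc_{B_1}N_{v_j}\to0$.
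\end{lemma}

\begin{proof}
Let $e$ be the outer normal of the half-space, and take any points $x_j\in B_1$. The set $U_j-v_j(x_j)e_{n+1}$ is nested with $U_j$, and has $(x_j,0)$ on its boundary. By (M1) and (M3), every subsequential limit of these sets is a half-space with outer normal $e$. By (M1) again, $N_{v_j}(x_j)\to e$.
\end{proof}

The next lemma is known, see \cite{CMS}; we include a short proof. Cones have vertex at the origin and nonempty boundary.

\begin{lemma}\label{lem:cones}
Let $\mathcal C,\mathcal C'\subset\R^{n+1}$ be minimizing cones, and assume that $\mathcal C$ is not a half-space. Then $L=\{X:\mathcal C+X=\mathcal C\}$ is a linear space of dimension at most $n-7$. If $\mathcal C$ and $\mathcal C'+X$ are nested, then $X\in L$.
\end{lemma}

\begin{proof}
The set $L$ is a group invariant under dilations, hence a linear space. The cone $\mathcal C$ is the product of $L$ and a singular minimizing cone in $L^\perp$. So $\dim L^\perp\ge8$ by Simons' theorem \cite[Chapter 10]{Gi84}.

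Passing to the complements if necessary, assume that $\mathcal C'+X\subset\mathcal C$. By dilation, $\mathcal C'+tX\subset\mathcal C$ for all $t>0$. Thus $\mathcal C'\subset\mathcal C$, and $\mathcal C'=\mathcal C$ by (M4). Suppose that $X\notin L$. Then (M4) shows that $\mathcal C+X$ and $\mathcal C$ have disjoint boundaries. Hence $X$ is interior to $\mathcal C$, and $-X$ is exterior to it. It follows that $\mathcal C$ is the epigraph, in the direction $X$, of a locally bounded and positively $1$-homogeneous function. This function locally minimizes the area, so it is smooth \cite[Theorems 14.9 and 14.13]{Gi84}, and therefore linear. This is a contradiction.
\end{proof}

\subsection{The set where $\rho$ is small}
In the next two propositions, $v$ is as in Theorem \ref{thm:bounded}.

\begin{proposition}\label{prop:size}
If $n\le7$, then $\rho\ge c$ in $B_2$. If $n\ge8$ and $0<q<8$, then $|\{\rho<r\}|\le Cr^q$ for all $r>0$. In particular, $\int_{B_2}\rho^{-q}\,dx\le C$ whenever $0<q<p_n$.
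\end{proposition}

\begin{proof}
Let $\Theta(x,r)$ be the monotone quantity of (M2) at the point $(x,v(x))$. Given $\sigma\in(0,1)$, we call $x\in B_2$ \emph{conical at scale $r$} if
\[
r\le\sigma^2\qquad\text{and}\qquad\Theta(x,r/\sigma)-\Theta(x,\sigma r)\le\sigma .
\]
Fix $\tau\in(0,1/2)$. We claim that the following holds for $\sigma=\sigma(n,\tau)$ small enough. If $x$ is conical at scale $r$ and $\rho(x)<r$, then $n\ge8$, and all the points of $B_r(x)$ that are conical at scale $r$ lie within distance $\tau r$ of one affine space of dimension $n-8$.

Suppose that the claim fails for a sequence $\sigma_j\to0$. We translate and rescale the counterexamples $v_j$ so that $x=0$, $v_j(0)=0$ and $r=1$. By (M1) and (M2), a subsequence of the subgraphs $U_j$ converges to a minimizing cone $\mathcal C$. Since $\osc_{B_1}N_{v_j}>\delta$, Lemma \ref{lem:halfspace} shows that $\mathcal C$ is not a half-space. We have $\mathcal C-e_{n+1}\subset\mathcal C$, so the space $L$ of Lemma \ref{lem:cones} contains $e_{n+1}$. Hence $n\ge8$ and $\dim\pi(L)\le n-8$.

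As the claim fails, there are points $x_j\in B_1$, conical before the rescaling, with $\dist(x_j,\pi(L))\ge\tau$. Along a subsequence $x_j\to x'$, and the sets $U_j-v_j(x_j)e_{n+1}$ converge to $\mathcal C'+(x',0)$ for some minimizing cone $\mathcal C'$. This limit is nested with $\mathcal C$. By Lemma \ref{lem:cones} we get $x'\in\pi(L)$, which is impossible. The claim is proved.

Let $\rho(x)<\tau^k$, and let $I(x)$ be the set of the indices $i\in\{0,\dots,k-1\}$ such that $x$ is not conical at scale $\tau^i$. The intervals $(\sigma\tau^i,\tau^i/\sigma)$ have bounded overlap, and $\Theta(x,\cdot)$ is monotone and bounded. So $I(x)$ has at most $J=J(n,\tau)$ elements. If $n\le7$, the claim forces $k\le J$, and we are done.

Let $n\ge8$. There are at most $(k+1)^J$ possible sets $I$. For each of them, let $n_i$ be the least number of balls of radius $\tau^i$, centred in $\{x:\rho(x)<\tau^k,\ I(x)=I\}$, that cover this set. With $C_0=C_0(n)$ we have $n_0\le C_0$ and $n_{i+1}\le C_0\tau^{-n}n_i$. For $i<k$ not in $I$, the claim improves this to $n_{i+1}\le C_0\tau^{8-n}n_i$. Therefore
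\[
|\{\rho<\tau^k\}|\le C(k+1)^J\,C_0^k\,\tau^{8(k-J)} .
\]
It remains to choose $\tau$ with $C_0\tau^{8-q}\le1/2$.
\end{proof}

\begin{proposition}\label{prop:nondeg}
There exist $r_1,c_1\in(0,1)$, depending only on $n$, such that
\[
\rho(x)<r_1\quad\Longrightarrow\quad|B_1(x)\cap\{|A_v|>1\}|\ge c_1 .
\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples with $r_1=1/j$ and $c_1=j^{-n-1}$. After a translation and a dilation by the factor $j$, we obtain $v_j\in C^\infty(B_j)$ with
\[
v_j(0)=0,\qquad|H_{v_j}|\le1/j,\qquad|\{|A_{v_j}|>1/j\}|\le1/j,\qquad\osc_{B_1}N_{v_j}>\delta .
\]
A subsequence of the subgraphs $U_j$ converges to a minimizer $U$ with $0\in\de U$. By Lemma \ref{lem:halfspace}, $U$ is not a half-space.

Let $X$ be a regular point of $\de U$, and let $X_j\in\de U_j$ converge to $X$. For every sequence $\eps_j\to0$, the sets $(U_j-X_j)/\eps_j$ converge to a half-space, because the boundaries converge in $C^1$ near $X$. By Lemma \ref{lem:halfspace}, there is then $r>0$ such that $\osc_{B_r(\pi X_j)}N_{v_j}\le\delta$ for all large $j$. The last part of Proposition \ref{prop:flat}, rescaled, shows that $\de U$ is flat near $X$.

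The singular set has dimension at most $n-7$, so it neither disconnects a hyperplane nor contains the intersection of two. Hence $\de U$ is a locally finite union of parallel hyperplanes. Minimality allows only one of them, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $x\in B_1$ and $r=\rho(x)/10$. We apply \eqref{eq:exp} to $(v(x+r\,\cdot)-v(x))/r$ and get
\[
|B_{r/2}(x)\cap\{|A_v|>t\}|\le Ce^{-ctr}\,|B_{3r}(x)\cap\{|A_v|>1\}|
\]
for $t\ge1/r$. For $1\le t<1/r$ this inequality is trivial. By Vitali's lemma we can cover $B_1$ with balls $B_{r_i/2}(x_i)$ of this kind, such that the balls $B_{r_i/10}(x_i)$ are disjoint. Since $\rho$ is $1$-Lipschitz, the balls $B_{3r_i}(x_i)$ have bounded overlap, and $\rho$ is comparable to $r_i$ on each of them. Summing, we find
\[
|B_1\cap\{|A_v|>t\}|\le Ct^{-q}\int_{B_2\cap\{|A_v|>1\}}\rho^{-q}\,dx .
\]
If $\rho\ge r_1$ in $B_2$, this is the assertion. If not, then $|B_4\cap\{|A_v|>1\}|\ge c_1$ by Proposition \ref{prop:nondeg}, while the integral is at most $C$ by Proposition \ref{prop:size}.
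\end{proof}

\section{From bounded data to measure data}\label{sec:proofs}

In this section $u$ is a weak solution and $\overline{B_{10}}\subset\Omega$. For $q\ge2$ and $\Lambda\ge1$ we set
\[
m_q(\Lambda)=\Lambda^{-q}+\int_{B_{10}}\min\Big\{\frac{|H|}\Lambda,\frac{|H|^q}{\Lambda^q}\Big\}\,dx+\frac{|\mu^s|(B_{10})}\Lambda .
\]
Clearly
\begin{equation}\label{eq:m1}
m_q(\Lambda)\le\big(1+|\mu|(B_{10})\big)/\Lambda .
\end{equation}
If $\mu^s=0$, $1<p<q$ and $K\ge2$, then summing geometric series gives
\begin{equation}\label{eq:mp}
\sum_{k\ge0}K^{kp}\,m_q(K^k)\le C\Big(1+\int_{B_{10}}|H|^p\,dx\Big).
\end{equation}

\subsection{Truncation of the mean curvature}

\begin{proposition}\label{prop:trunc}
For every $\Lambda\ge1$ there are functions $v_j\in C^\infty(\R^n)$ with $|H_{v_j}|\le\Lambda$, which converge in $L^1_{\rm loc}$ to some $v\in BV_{\rm loc}(\R^n)$ and have the following properties.
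\begin{itemize}
\item[(i)] For every $q\ge2$,
\[
\limsup_{j\to\infty}\int_{B_9}|H_{v_j}|^q\,dx\le C\Lambda^qm_q(\Lambda),\qquad|B_9\cap\{v\ne u\}|\le Cm_q(\Lambda).
\]
\item[(ii)] There is an open set $O$ of full measure such that $v_j\to v$ in $C^1_{\rm loc}(O)$, and weakly in $W^{2,q}_{\rm loc}(O)$ for all finite $q$.
\item[(iii)] If $u$ is smooth, then $O=\R^n$.
\item[(iv)] We have $\dv T_v=h\Leb n$, with $h=\tr A_v$ and $|h|\le\Lambda$. For $0\le\eta\in C^1_c(B_{10})$,
\begin{align*}
\int\eta|h|\,dx&\le\int\eta\,d|\mu|+2\int|\nabla\eta|\,dx,\\
\int_{\{v\ne u\}}\eta|h|\,dx&\le\int\eta\,d|\mu^s|+\int_{\{v\ne u\}}\big(\eta|H|+2|\nabla\eta|\big)\,dx .
\end{align*}
\end{itemize}
\end{proposition}

\begin{proof}
We view $B_{10}$ as a subset of the torus $\mathbb T=\R^n/(100\,\mathbb Z)^n$. Choose $u_j\in C^\infty(\mathbb T)$, bounded in $BV(\mathbb T)$, with $\|u_j-u\|_{L^1(B_{10})}\le j^{-2}$. If $u$ is smooth, we let all the $u_j$ be equal to one smooth extension of $u|_{B_{10}}$. We define $v_j$ by
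\begin{equation}\label{eq:penal}
H_{v_j}=h_j:=\Lambda\tanh\big(j(v_j-u_j)\big)\quad\text{on }\mathbb T .
\end{equation}
To solve this equation, let $L$ be the Lipschitz constant of $u_j$. Modify the area integrand for $|\xi|>L+1$ so that it becomes smooth and uniformly convex, with bounded Hessian. The modified equation has a smooth solution $v_j$, by the direct method and elliptic regularity. Let $z\in\R^n$, and let $x$ be a maximum point of $v_j(\cdot+z)-v_j$. Ellipticity gives $h_j(x+z)\le h_j(x)$, that is,
\[
v_j(x+z)-v_j(x)\le u_j(x+z)-u_j(x)\le L|z| .
\]
So $|\nabla v_j|\le L$, and $v_j$ solves \eqref{eq:penal}.

Testing \eqref{eq:penal} with $v_j-u_j$ shows that $v_j$ is bounded in $BV(\mathbb T)$. Along a subsequence, $v_j\to v$ in $L^1$ and a.e., and $h_j\to h$ weakly-$*$ in $L^\infty$. Let $\tilde h_j=\Lambda\tanh(j(v_j-u))$. Then
\begin{equation}\label{eq:htilde}
\|h_j-\tilde h_j\|_{L^1(B_{10})}\le\Lambda/j,\qquad\tilde h_j\to\Lambda\sign(v-u)\quad\text{a.e.\ in }B_{10}\cap\{v\ne u\}.
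\end{equation}
In particular $h=\Lambda\sign(v-u)$ a.e.\ in $B_{10}\cap\{v\ne u\}$.

(i) Let $\zeta\in C^\infty_c(B_{10};[0,1])$ be equal to $1$ on $B_9$. We use Lemma \ref{lem:kato} for $v_j$, with $\eta=\zeta^q$ and with $\psi$ chosen so that $\psi(v_j-u)=|\tilde h_j|^{q-2}\tilde h_j$. By \eqref{eq:htilde},
\[
\int\zeta^q|\tilde h_j|^q\le\int\zeta^{q-1}|\tilde h_j|^{q-1}\big(|H|+C\big)+\Lambda^{q-1}|\mu^s|(B_{10})+\Lambda^q/j .
\]
On the set $\{|H|>\Lambda\}$ we bound $|\tilde h_j|^{q-1}|H|$ by $\Lambda^{q-1}|H|$. To the rest of the integral we apply Young's inequality. We obtain $\limsup_j\int\zeta^q|\tilde h_j|^q\le C\Lambda^qm_q(\Lambda)$, and both estimates follow from \eqref{eq:htilde}.

(ii) By (M1), the subgraph $U$ of $v$ is a $\Lambda$-minimizer. Let $O$ be the projection of the set of regular points of $\de U$ where the normal is not horizontal. By (M1), $O$ is open and $v_j\to v$ in $C^1_{\rm loc}(O)$. The bounds in $W^{2,q}_{\rm loc}(O)$ then follow from \cite[Theorem 9.11]{GT}. Every Lebesgue point of $v$ belongs to $\pi(\de U)$. The singular set has null projection, and by the area formula so does the set of regular points with horizontal normal. So $O$ has full measure.

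(iii) In this case the $v_j$ are equi-Lipschitz. They are therefore bounded in $W^{2,q}(\mathbb T)$ for all finite $q$.

(iv) The first assertions follow from (ii). Next we use Lemma \ref{lem:kato} for $v_j$ with $\psi(s)=\tanh(s/\eps)$. Letting $\eps\to0$ and then $j\to\infty$ gives the first inequality, by \eqref{eq:htilde} and because $\sign(v_j-u)\tilde h_j=|\tilde h_j|$. Letting $j\to\infty$ and then $\eps\to0$ gives the second.
\end{proof}

\subsection{The a priori estimate}

\begin{proof}[Proof of Theorem \ref{thm:CZ} for $p<p_n$]
By scaling and exhaustion we may assume that $R=5$ and that $u$ is smooth near $\overline{B_{10}}$. Fix $q$ with $\max\{p,2\}<q<p_n$. Given $\Lambda\ge1$, let $v$ be as in Proposition \ref{prop:trunc}. Then $v\in W^{2,4n}_{\rm loc}(\R^n)$ and $|H_v|\le\Lambda$ a.e. If $\phi_\eps$ is a standard mollifier and $v^\eps=v*\phi_\eps$, then
\[
H_{v^\eps}(x)-(H_v*\phi_\eps)(x)=\int\phi_\eps(x-y)\big(a(\nabla v^\eps(x))-a(\nabla v(y))\big):D^2v(y)\,dy .
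\]
This is $O(\eps^{3/4}\eps^{-1/4})$ uniformly on $B_{10}$, with a constant depending on $v$. So $|H_{v^\eps}|\le2\Lambda$ there for small $\eps$. Also $A_{v^\eps}\to A_v$ a.e.

Let $K\ge2$ and $s+2/\Lambda\le9$. We cover $B_s$ with balls of radius $1/(2\Lambda)$ centred in $B_s$, whose fourfold enlargements have bounded overlap. We apply Theorem \ref{thm:bounded}, rescaled, to $v^\eps$ on each of them with $t=K/2$. Summing and letting $\eps\to0$, we get
\[
|B_s\cap\{|A_v|>K\Lambda\}|\le C_*K^{-q}\,|B_{s+2/\Lambda}\cap\{|A_v|>\Lambda\}|,
\]
where $C_*=C_*(n,q)$. Now $A_v=A_u$ a.e.\ in $\{v=u\}$. By Proposition \ref{prop:trunc}(i), the same inequality holds for $u$, with the extra term $Cm_q(\Lambda)$ on the right.

Set $s_0=9$ and $s_{k+1}=s_k-2K^{-k}$, so that $s_k\ge5$ for all $k$. Let $d_k=|B_{s_k}\cap\{|A_u|>K^k\}|$. The choice $\Lambda=K^k$ gives
\[
d_{k+1}\le C_*K^{-q}d_k+Cm_q(K^k).
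\]
We fix $K$ with $C_*K^{p-q}\le1/2$, multiply by $K^{(k+1)p}$, and sum over finitely many $k$. By \eqref{eq:mp},
\[
\sum_{k\ge0}K^{kp}d_k\le C\Big(1+\int_{B_{10}}|H_u|^p\,dx\Big),
\]
and \eqref{eq:CZ} follows.
\end{proof}

The failure of \eqref{eq:CZ} for $p\ge p_n$ is shown in Example \ref{ex:simons}.

\subsection{Regularity of weak solutions}
Let $q\ge2$ be any exponent for which \eqref{eq:CZ} holds. We apply \eqref{eq:CZ} to the functions $v_j$ of Proposition \ref{prop:trunc}. By (i), (ii) and weak lower semicontinuity,
\begin{equation}\label{eq:Av}
\int_{B_4}|A_v|^q\,dx\le\limsup_{j\to\infty}\int_{B_4}|A_{v_j}|^q\,dx\le C\Lambda^qm_q(\Lambda).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to prove the theorem with $B_1$ and $B_{10}$ in place of $B_R$ and $B_{2R}$, assuming $\overline{B_{10}}\subset\Omega$. Indeed, one can then cover $B_R$ with a bounded number of balls of radius $R/40$. The sum of $C/R$ and of the functions $g$ associated with the doubles of these balls has the required properties.

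We write $v^\Lambda$ and $h^\Lambda$ for the functions $v$ and $h$ of Proposition \ref{prop:trunc}, and we put $E_\Lambda=B_9\cap\{v^\Lambda\ne u\}$. By \eqref{eq:m1}, $|E_\Lambda|\to0$ as $\Lambda\to\infty$. By Proposition \ref{prop:trunc}(ii), $u$ has second derivatives in the Lusin sense in $B_9$.

\emph{The trace of $A_u$.} Almost everywhere in $B_9\setminus E_\Lambda$ we have $T_{v^\Lambda}=T_u$ and $h^\Lambda=\tr A_u$. Hence $h^\Lambda\Leb n\to\mu$ in the sense of distributions in $B_9$. The first inequality in Proposition \ref{prop:trunc}(iv) shows that $\tr A_u\in L^1(B_9)$. Therefore $h^\Lambda\chi_{B_9\setminus E_\Lambda}\to\tr A_u$ in $L^1(B_9)$, and the measures $h^\Lambda\chi_{E_\Lambda}\Leb n$ converge to $\mu-(\tr A_u)\Leb n$. By the second inequality, the total variation of this limit is at most $|\mu^s|$. So the limit is singular, which means that $\tr A_u=H$ a.e.

\emph{Good sets.} Let $2\le q<p_n$ and $\Lambda=2^k$, with $k\ge0$. Consider the sets
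\[
W_j=\{x\in B_1:\ \osc_{B_{r_1/\Lambda}(x)}N_{v_j}>\delta\}.
\]
For $x\in W_j$, Proposition \ref{prop:nondeg}, rescaled, gives $|B_{1/\Lambda}(x)\cap\{|A_{v_j}|>\Lambda\}|\ge c_1\Lambda^{-n}$. By Vitali's lemma, $|W_j|\le C|B_2\cap\{|A_{v_j}|>\Lambda\}|$. By \eqref{eq:Av} and Fatou's lemma, the set $W=\liminf_jW_j$ has measure at most $Cm_q(\Lambda)$. If $x\in B_1\setminus W_j$, then
\[
|N_{v_j}(x)-N_{v_j}(x')|^2\le C\Lambda|x-x'|\qquad\text{for all }x' .
\]
This follows from \eqref{eq:half} when $|x-x'|<r_1/(20\Lambda)$, and it is trivial otherwise. Passing to the limit, we get the same inequality for $N_v$, whenever $x\in B_1\cap O\setminus W$ and $x'\in O$.

Let $G_k$ be the set of the points of $B_1\cap O\setminus W$ where $\nabla u=\nabla v$ and $|A_u|\le\Lambda$. It does not depend on $q$. By Proposition \ref{prop:trunc}(i), \eqref{eq:Av} and Chebyshev's inequality,
\begin{equation}\label{eq:Gk}
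|B_1\setminus G_k|\le Cm_q(2^k).
\end{equation}
For $x,x'\in G_k$ we have
\begin{equation}\label{eq:onGk}
|A_u(x)|\le2^k,\qquad|N_u(x)-N_u(x')|^2\le C2^k|x-x'| .
\end{equation}

\emph{Conclusion.} Define
\[
g_0=1+\sum_{k\ge0}2^k\chi_{B_1\setminus G_k} .
\]
The set $\{g_0>2^k\}$ is contained in $\bigcup_{i\ge k}(B_1\setminus G_i)$. So \eqref{eq:Gk} with $q=2$ and \eqref{eq:m1} give \eqref{eq:weak} for $g_0$. Moreover $g_0^p\le C\big(1+\sum_k2^{kp}\chi_{B_1\setminus G_k}\big)$, so \eqref{eq:Gk} with $q>p$ and \eqref{eq:mp} give \eqref{eq:strong} for $g_0$. Suppose that $g_0(x)$ and $g_0(x')$ are finite, and let $k$ be the least index such that $x,x'\in G_k$. Then $2^k\le2(g_0(x)+g_0(x'))$. By \eqref{eq:onGk}, the function $g=Cg_0$ satisfies \eqref{eq:pointwise}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) Let $0<|z|\le R/2$. By \eqref{eq:pointwise} and \eqref{eq:weak},
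\begin{align*}
\int_{B_{R/2}}|N_u(x+z)-N_u(x)|^2\,dx&\le2\int_{B_R}\min\{4,|z|g\}\,dx\\
&\le C|z|\log\frac R{|z|}\,\Big(R^{n-1}+|\mu|(B_{2R})\Big).
\end{align*}
In the same way, $\int_{B_{R/2}}|N_u(x+z)-N_u(x)|^{2p}\,dx\le C|z|^p\int_{B_R}g^p\,dx$. Both claims follow.

(ii) Apply \eqref{eq:CZ}, on slightly smaller balls, to $u=w/\eps$. As $\eps\to0$, the matrix $DT_u$ converges locally uniformly to $D(\nabla w/|\nabla w|)$. The eigenvalues of the latter are $0$ and the principal curvatures of the level sets.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The range of exponents}

\begin{example}\label{ex:simons}
For $n\ge8$ we construct a weak solution $u\in W^{1,1}_{\rm loc}\cap C^0$ with $\mu=H\Leb n$ and $H$ bounded, such that $A_u\notin L^8_{\rm loc}$. It suffices to do this for $n=8$, and then to add variables on which $u$ does not depend.

Let $E=\{(x',x'')\in\R^4\times\R^4:|x'|>|x''|\}$, so that $\de E$ is the Simons cone. By \cite{BDG,HS} there is a smooth area minimizing hypersurface $\Sigma\subset E$ which meets every ray of $E$ exactly once, and transversally. Outside a ball, $\Sigma$ is the normal graph over $\de E$ of a function whose derivatives of order $k\ge0$ are $O(|x|^{-2-k})$. Let $t$ be the $1$-homogeneous function on $E$ that equals $1$ on $\Sigma$, and set
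\[
\nu=\nabla t/|\nabla t|,\qquad J=1/|\nabla t|=x\cdot\nu/t .
\]
Then $\dv\nu=0$ and $J$ is $0$-homogeneous. By the asymptotics of $\Sigma$, the functions $J$ and $x\cdot\nabla^\Sigma J$ are bounded on $\Sigma$.

Let $u=\sqrt t$ on $E$, and extend it by $u(x'',x')=-u(x',x'')$. The function $u$ is continuous. It belongs to $W^{1,1}_{\rm loc}$ by the coarea formula, because its level sets have locally uniformly bounded area. In $E$ we have
\[
T_u=\frac{\nu}{\sqrt{1+4tJ^2}},\qquad|H_u|\le2\,|\de_\nu(tJ^2)|=2\,|J+2tJ\de_\nu J| .
\]
The last expression is $0$-homogeneous. On $\Sigma$, Euler's identity gives $J\de_\nu J=-x\cdot\nabla^\Sigma J$. So $H_u$ is bounded. The field $T_u$ is bounded, and it is continuous across $\de E\setminus\{0\}$. Hence $\dv T_u=H_u\Leb n$, and $u$ is a weak solution on every ball.

On the directions tangent to a level set of $u$, the second fundamental form of the graph is $|T_u|$ times that of the level set. Since $\Sigma$ is not flat, $|A_u(x)|\ge c/|x|$ near the vertex of some open cone. Therefore $A_u\notin L^8(B_1)$.

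This also completes the proof of Theorem \ref{thm:CZ}. If \eqref{eq:CZ} held for some $p\ge8$, we could use \eqref{eq:Av} for this solution, with $q=p$. The right-hand side of \eqref{eq:Av} is then at most $C(1+\int_{B_{10}}|H|^p)$. Letting $\Lambda\to\infty$, we would get $A_u\in L^p(B_4)$.
\end{example}

\begin{example}
The inequality \eqref{eq:CZ} fails for $p=1$. Indeed, apply it to $u(x)=\eps k^{-1}\phi(kx)$, with $\phi$ smooth and periodic, and let $k\to\infty$ and then $\eps\to0$. We would obtain $\|D^2\phi\|_{L^1}\le C\|\Delta\phi\|_{L^1}$ on the torus, which is false for the mollifications of the Green function.
\end{example}

\subsection{The differentiability of the normal}
The function $u=|x_1|$ is a weak solution whose datum is a multiple of the area measure of a hyperplane, and $N_u\notin W^{1/2,2}_{\rm loc}$. The next example shows that no estimate independent of $u$ can give more than half a derivative, even in $L^1$ and for bounded data. This is in contrast with the $p$-Laplace equation, whose flux has almost one derivative for measure data \cite{AKM}, and a full derivative for $L^2$ data \cite{CM}.

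\begin{example}
For small $\eps>0$ let
\[
u(x)=\frac{x_2}\eps+\frac\eps2\,\sin\frac{x_1}\eps\,\sin\frac{x_2}{\eps^2} .
\]
Then $|u_1|\le1/2$ and $1/2\le\eps u_2\le3/2$, while $u_{11}=O(\eps^{-1})$, $u_{12}=O(\eps^{-2})$ and $u_{22}=O(\eps^{-3})$. Hence
\[
H_u=\frac{(1+u_2^2)u_{11}-2u_1u_2u_{12}+(1+u_1^2)u_{22}}{(1+|\nabla u|^2)^{3/2}}
\]
is bounded independently of $\eps$. The first component of $N_u$ has size comparable to $\eps|u_1|$, and it changes sign under the translation by $z=\pi\eps^2e_2$. Therefore
\[
\int_{B_1}|N_u(x+z)-N_u(x)|\,dx\ge c\,\eps\ge c\,|z|^{1/2}.
\]
\end{example}

\appendix

\section{A John--Nirenberg lemma for boxes}

We keep the setting of Section \ref{sec:flat}, and write $Q(X,\ell)=Q_1(X,\ell)$. The argument below is a local form of that of \cite{JN,CW}.

\begin{lemma}\label{lem:JN}
Let $F\ge0$ be continuous in $Z_3$, and let $\ell_0\le1/10$. Assume that
\[
\fint_Q|F-F_Q|\le C_0,\qquad F_Q\le C_0\ell^{-1/4}
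\]
for all $Q=Q(X,\ell)$ with $X\in Z_2$ and $\ell\le\ell_0$. Then, with constants depending on $n$, $\ell_0$ and $C_0$,
\[
|Z_1\cap\{F>t\}|\le Ce^{-ct}\,|Z_2\cap\{F>2\}|\qquad\text{for all }t\ge2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:harnack} with $r=5\ell$, there is $\kappa=\kappa(n)\ge5$ with the following property. If $Q(X',\ell')$ meets $Q=Q(X,\ell)$ and $\ell'\le2\ell$, then $Q(X',\ell')\subset Q^*:=Q(X,\kappa\ell)$. So Vitali's argument applies: every family of such boxes has a countable disjoint subfamily $\{Q_i\}$ such that the $Q_i^*$ cover its union.

Let $\ell_1=\ell_0/(2\kappa)$. We call $Q=Q(X,\ell)$ \emph{interior} if $X\in Z_2$ and $\ell\le\ell_1\dist(X,\de Z_2)$. In this case $Q\subset Z_2$ and $\fint_{Q^*}|F-F_Q|\le C$. Moreover, $Q(X',\ell')$ is interior whenever $X'\in Q$ and $\ell'\le\ell/2$. Define
\[
\Psi(t)=\sup_{Q\text{ interior}}\frac{|Q\cap\{|F-F_Q|>t\}|}{|Q|} .
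\]

Fix an interior box $Q=Q(X,\ell)$ and a large constant $b$. For $X'\in Q$, the mean of $F$ on $Q(X',\ell/(2\kappa))\subset Q^*$ differs from $F_Q$ by at most $C<b$. If $|F(X')-F_Q|>b$, then by continuity there is $\ell'<\ell/(2\kappa)$ with $|F_{Q(X',\ell')}-F_Q|=b$. From these boxes we extract a disjoint family $\{Q_i\}$ as above. The boxes $Q_i^*$ are interior, and
\[
|F_{Q_i^*}-F_Q|\le b+C,\qquad\sum_i|Q_i^*|\le\frac Cb\int_{Q^*}|F-F_Q|\le\frac Cb|Q| .
\]
Hence $\Psi(t+b+C)\le(C/b)\Psi(t)$ for all $t\ge0$. Taking $b\ge2C$, we obtain $\Psi(t)\le Ce^{-ct}$.

Now let $b'=3+2C_0+C_0(\ell_1/\kappa)^{-1/4}$. For each $X\in Z_1$ with $F(X)>b'$ there is $\ell<\ell_1/\kappa$ such that $F_{Q(X,\ell)}=b'$. We extract again a disjoint family $\{Q_i\}$. The boxes $Q_i^*$ are interior, and $F_{Q_i^*}\le b'+C$. By Chebyshev's inequality, $F>2$ on at least half of each $Q_i$. Therefore, for $t>b'+C$,
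\[
|Z_1\cap\{F>t\}|\le\Psi(t-b'-C)\sum_i|Q_i^*|\le Ce^{-ct}\,|Z_2\cap\{F>2\}| .
\]
For $2\le t\le b'+C$ the estimate is trivial.
\end{proof}

\end{document}
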